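\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Ra}{\mathcal R}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\Ex}{\mathcal E}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The noncommutative Carleson--Hunt theorem below $L_2$]
{The noncommutative Carleson--Hunt theorem below $L_2$: trigonometric versus Vilenkin series}
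\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bilateral almost uniform convergence of the partial sums of noncommutative Fourier series in $L_p$ for $p<2$. For the trigonometric system we prove the noncommutative Carleson--Hunt maximal inequality for $7/4<p<\infty$, both for operator-valued functions and on quantum tori. For every Vilenkin system, the Walsh system included, we show that convergence fails for all $p<2$, even along a lacunary sequence. The main tool for the positive result is a decomposition of operator matrices along dyadic squares, which yields bounds for a trilinear triangular truncation.
\end{abstract}

\maketitle

\section{Introduction}

For an integrable function $f$ on the circle, let
\[
S_n(f)(t)=\sum_{|k|\le n}\widehat f(k)e^{2\pi ikt}.
\]
Carleson \cite{Ca} proved that $S_n(f)\to f$ almost everywhere when $f\in L_2$, and Hunt \cite{Hu} carried the theorem to every $p>1$. The same statements hold for the Walsh system \cite{Bi,Sj} and for bounded Vilenkin systems \cite{Go}. The proofs are so similar that the Walsh system is routinely used as a model for the trigonometric one.

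In a von Neumann algebra, almost everywhere convergence is replaced by bilateral almost uniform (b.a.u.) convergence; see Appendix \ref{app}. Maximal functions are replaced by the norms $L_p(\ell_\infty)$ of Pisier and Junge. Much is known about summation methods. Chen, Xu and Yin \cite{CXY} treated Fej\'er, Poisson and Bochner--Riesz means on quantum tori, and Hong, Wang and Wang \cite{HWW} treated approximate identities on groups and quantum groups. Jiao, Luo, Zhao and Zhou \cite{JLZZ} proved that the Ces\`aro means of noncommutative Vilenkin--Fourier series of bounded type converge b.a.u.\ in $L_p$ for $1\le p<\infty$.

This paper concerns the partial sums themselves, and in particular Hunt's range $p<2$. We find that the two systems behave differently there. Our first main result is for the trigonometric system.

\begin{theorem}\label{main}
Let $\M$ be a semifinite von Neumann algebra, let $\N=L_\infty(\T)\bar\otimes\M$, and let $7/4<p<\infty$. Then
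\[
\|(S_n(f))_{n\ge0}\|_{L_p(\N,\ell_\infty)}\le c_p\|f\|_{L_p(\N)},\qquad f\in L_p(\N),
\]
and $S_n(f)\to f$ b.a.u.
\end{theorem}

The proof handles all these exponents at once, but the point of the theorem is that it crosses $p=2$. We do not settle the range $1<p\le7/4$, and we do not claim that $7/4$ is optimal.

The theorem transfers to the quantum torus $\T^d_\theta$, whose elements have Fourier series $\sum_{k\in\Z^d}\widehat x(k)U^k$; see \cite{CXY}.

\begin{corollary}\label{tori}
Let $7/4<p<\infty$ and $x\in L_p(\T^d_\theta)$. The square partial sums $S_n(x)=\sum_{|k|_\infty\le n}\widehat x(k)U^k$ satisfy
\[
\|(S_n(x))_{n\ge0}\|_{L_p(\T^d_\theta,\ell_\infty)}\le c_{p,d}\|x\|_p,
\]
and they converge to $x$ b.a.u.
\end{corollary}

Our second main result is for the noncommutative Vilenkin systems in the hyperfinite $\mathrm{II}_1$ factor $\Ra$. Their partial sums converge in norm in $L_p(\Ra)$ for $1<p<\infty$ \cite{DFPS}, and they are uniformly of weak type $(1,1)$ \cite{HZ}. Nevertheless, pointwise convergence fails below $L_2$ in the strongest sense.

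\begin{theorem}\label{div}
Let $m=(m_k)_{k\ge0}$ be any sequence of integers $m_k\ge2$, and let $S_n$ be the partial sums for the associated Vilenkin system in $\Ra$. There is $x\in\bigcap_{1\le p<2}L_p(\Ra)$ with the following properties.
\begin{enumerate}[{\rm (i)}]
\item $\sup_n\|eS_n(x)e\|_\infty=\infty$ for every nonzero projection $e$.
\item There is a lacunary sequence $(n_k)$ such that $(S_{n_k}(x))_k$ does not converge b.a.u.
\end{enumerate}
The same holds for the classical Vilenkin system on $G_m$ and operator-valued functions, with $L_\infty(G_m)\bar\otimes\Ra$ in place of $\Ra$.
\end{theorem}

In particular, the Ces\`aro means in \cite{JLZZ} cannot be replaced by partial sums when $p<2$. It also follows that no argument which applies equally to the Walsh system can prove Theorem \ref{main}.

Let us describe the proof of Theorem \ref{main}. By duality and transference it reduces to an estimate for the trilinear form
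\[
\sum_{a+b+c\ge 2^N}\tau(F_{ab}G_{bc}H_{ca})
\]
on operator matrices (Theorem \ref{tri}). Going up the tree of dyadic squares, we split each matrix into a sum of low-rank jumps and a remainder with small blocks. A telescoping argument controls the remainders (Proposition \ref{remainder}), and this is enough to reach $p=2$. To go below $2$, we must prevent the jumps from piling up on a subspace of small trace. This is the main difficulty, and it is resolved in Proposition \ref{structure}. The jumps can then be estimated by ordinary triangular truncations. This last step uses the order of $\Z$ in a way that has no Walsh counterpart.

We now compare our results with earlier work. Hyt\"onen and Lacey \cite{HL1,HL2} proved Carleson--Hunt theorems for functions with values in $L_p(\M)$, $1<p<\infty$, for both the trigonometric and the Walsh system. Their conclusion is convergence in the norm of $L_p(\M)$ at almost every point. Theorem \ref{div} shows that this does not imply b.a.u.\ convergence. Hong and Ricard \cite{HR} showed that one-sided almost uniform convergence of martingales fails for $p<2$, but in that setting b.a.u.\ convergence survives. The mechanism behind Theorem \ref{div} is related to the fact that Vilenkin partial sums are $R$-bounded only in spaces with Pisier's property $(\alpha)$; see Chen and Hong \cite{CH}. Our trilinear form is the Schur multiplier version of the bilinear Hilbert transform (compare \cite{CKV}); the vector-valued bounds of \cite{AU} do not cover H\"older triples of Schatten classes. The summation over sizes in Proposition \ref{remainder} follows the pattern of Lacey and Thiele \cite{LT}, and Lemma \ref{greedy} is an energy decrement argument in the spirit of Frieze and Kannan \cite{FK}.

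Section \ref{prelim} collects the known results that we use. Section \ref{transfer} deduces Theorem \ref{main} and Corollary \ref{tori} from the trilinear estimate, which is proved in Section \ref{proof}. Section \ref{counter} proves Theorem \ref{div} and ends with a question.

\smallskip
\textbf{Notations:} We write $\|x\|$ for the operator norm and $p'$ for the conjugate exponent of $p$. The relation $X\lesssim Y$ means $X\le cY$, where $c$ may depend on exponents and on the indicated parameters, but not on the algebra, the operators or $N$.

\section{Preliminaries}\label{prelim}

\subsection{Noncommutative Lebesgue spaces}
Let $\A$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. We refer to \cite{PX} for the spaces $L_p(\A)$ and the singular value function $\mu(t,x)$. The left and right supports of $x$ have the same trace, which we denote by $\rk x$. For $a,b\ge0$ and $x$ in $\A$ we write
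\[
x\prec(a,b)\qquad\text{if}\qquad\begin{pmatrix}a&x\\x^*&b\end{pmatrix}\ge0 .
\]
This holds if and only if $x=a^{1/2}zb^{1/2}$ for a contraction $z\in\A$. Such relations can be added. We always have $uv\prec(uu^*,v^*v)$ and $x\prec(|x^*|,|x|)$.

\subsection{Noncommutative vector-valued spaces}
The norm of $(x_n)$ in $L_p(\A,\ell_\infty)$ is the infimum of $\|a\|_{2p}\|b\|_{2p}$ over all factorizations $x_n=ay_nb$ with contractions $y_n$. For $1<p<\infty$, duality \cite[Proposition 2.1]{JX} gives
\begin{equation}\label{dual}
\|(x_n)\|_{L_p(\A,\ell_\infty)}\lesssim\sup\Big|\sum_n\tau(x_ng_n)\Big|,
\end{equation}
where the supremum is over finite sequences $g_n\ge0$ with $\|\sum_ng_n\|_{p'}\le1$.

\subsection{Noncommutative martingales}
Let $(\A_k)$ be an increasing sequence of von Neumann subalgebras with trace preserving conditional expectations $\Ex_k$.

\begin{lemma}[Cuculescu \cite{Cu}, Junge \cite{Ju}]\label{doob}
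Let $w\ge0$.
\begin{enumerate}[{\rm (i)}]
\item If $w\in L_1$ and $s>0$, there are increasing projections $\pi_k\in\A_k$ such that $\tau(\pi_k)\le\|w\|_1/s$ and $\|\pi_k^\perp\Ex_k(w)\pi_k^\perp\|\le s$ for all $k$.
\item If $w\in L_p$ with $1<p<\infty$, there is $\widetilde w$ such that $\|\widetilde w\|_p\lesssim\|w\|_p$ and $\Ex_k(w)\le\widetilde w$ for all $k$.
\end{enumerate}
\end{lemma}

\subsection{Triangular truncations}

\begin{lemma}[\cite{DDPS}]\label{trunc}
Let $(p_i)$ and $(p'_j)$ be two finite families of mutually orthogonal projections, let $\lambda_i,\lambda'_j$ be real numbers, and let $1<q<\infty$. Then
\[
\Big\|\sum_{\lambda_i\le\lambda'_j}p_ixp'_j\Big\|_q\le c_q\|x\|_q .
\]
The same holds with $<$, $\ge$ or $>$ in place of $\le$.
\end{lemma}

The case of two families follows from the usual one by placing $x$ in the upper right corner of a $2\times2$ matrix.

\subsection{Vilenkin systems}
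Given $m=(m_k)_{k\ge0}$, put $M_0=1$ and $M_{k+1}=m_kM_k$. On $G_m=\prod_k\Z_{m_k}$ let $r_k(t)=e^{2\pi it_k/m_k}$. The classical Vilenkin system is
\[
\psi_n=\prod_kr_k^{n_k},\qquad n=\sum_kn_kM_k,\quad 0\le n_k<m_k .
\]
Write $\Ra=\bigotimes_k\mathbb M_{m_k}$ with its normalized trace, and let $A_k$ and $B_k$ be the clock and shift matrices of the $k$-th factor. As in \cite{JLZZ}, the noncommutative Vilenkin system is the orthonormal basis
\[
W_n=\bigotimes_kA_k^{n_k}B_k^{n'_k},\qquad n=\sum_k(n_k+m_kn'_k)M_k^2,\quad0\le n_k,n_k'<m_k .
\]
In both cases $S_n$ is the sum of the terms of the Fourier series with index less than $n$.

\section{A trilinear triangular truncation and transference argument}\label{transfer}

Let $(P_j)_{0\le j<2^N}$ be mutually orthogonal projections in $\A$ with sum $1$. Define
\[
\Lambda(F,G,H)=\sum_{a+b+c\ge2^N}\tau(P_aFP_bGP_cH).
\]
Let $\mathcal H$ be the hexagon whose vertices are the permutations of $(\frac12,\frac12,0)$ and of $(\frac47,\frac3{14},\frac3{14})$. It lies in the plane where the three coordinates add up to $1$.

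\begin{theorem}\label{tri}
If $(1/p_1,1/p_2,1/p_3)$ lies in the relative interior of $\mathcal H$, then
\[
|\Lambda(F,G,H)|\lesssim\|F\|_{p_1}\|G\|_{p_2}\|H\|_{p_3}.
\]
\end{theorem}

The triple $(p,2p',2p')$ satisfies this hypothesis exactly when $7/4<p<\infty$. We pass from matrices to functions by the usual Toeplitz approximation; compare \cite{NR,CKV}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi=\int\otimes\,\tau$ be the trace of $\N$, and put $T_n(f)=\sum_{k\le n}\widehat f(k)e^{2\pi ikt}$ for $n\in\Z$. We claim that, for finite sequences $(y_n)$,
\begin{equation}\label{onesided}
\Big|\sum_n\varphi(T_n(f)y_ny_n^*)\Big|\lesssim\|f\|_p\Big\|\sum_ny_ny_n^*\Big\|_{p'} .
\end{equation}
By density we may assume that $f$ and the $y_n$ are trigonometric polynomials whose coefficients are bounded and have finite rank.

Let $L=2^{N-1}$ be larger than every $|n|$ that occurs. Consider matrices over $\M$ whose index set is the disjoint union of three sets $\{i\}$, $\{j\}$ and $\{(n,l)\}$, where $0\le i,j,l<L$. Give these indices the labels $L-i$, $j$ and $L+n$, respectively, and let $P_a$ be the diagonal projection onto the indices with label $a$. Put
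\[
F=\sum\widehat f(i-j)\otimes e_{i,j},\quad
G=\sum\widehat y_n(j-l)\otimes e_{j,(n,l)},\quad
H=\sum\widehat y_n(i-l)^*\otimes e_{(n,l),i}.
\]
The three labels add up to at least $2^N$ exactly when $i-j\le n$. Hence
\[
\lim_{L\to\infty}L^{-1}\Lambda(F,G,H)=\sum_n\varphi(T_n(f)y_ny_n^*).
\]
The map sending a function to its $L\times L$ Toeplitz matrix is positive and unital, and it multiplies the trace by $L$. Its norm on $L_q$ is therefore at most $L^{1/q}$. Applying this to $f$ and to the row $(y_n)$, we get
\[
\|F\|_p\le L^{1/p}\|f\|_p,\qquad
\|G\|_{2p'}\|H\|_{2p'}\le L^{1/p'}\Big\|\sum_ny_ny_n^*\Big\|_{p'}.
\]
Theorem \ref{tri} now gives \eqref{onesided}. Since $S_n=T_n-T_{-n-1}$, the maximal inequality follows from \eqref{dual}. The convergence follows as in Appendix \ref{app}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tori}]
For $w\in\Z^d$, the map $U^k\mapsto e^{2\pi i\langle w,k\rangle t}U^k$ is a trace preserving embedding of $\T^d_\theta$ into $L_\infty(\T)\bar\otimes\T^d_\theta$. By \eqref{onesided} and \eqref{dual}, the operators
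\[
T^w_n(x)=\sum_{\langle w,k\rangle\le n}\widehat x(k)U^k,\qquad n\in\Z,
\]
satisfy the maximal inequality on $L_p$. In particular each of them is bounded.

Let $w_1,\dots,w_{2d}$ be the coordinate vectors and their negatives. Let $\Omega_i$ be the set of $k$ for which $i$ is the first index with $\langle w_i,k\rangle=|k|_\infty$. The sets $\Omega_i$ partition $\Z^d$, and each is an intersection of $2d-1$ half-spaces of the above kind. So the part $x_i$ of $x$ with spectrum in $\Omega_i$ satisfies $\|x_i\|_p\le c_{p,d}\|x\|_p$. Since $S_n(x)=\sum_iT_n^{w_i}(x_i)$, the maximal inequality follows, and Appendix \ref{app} gives the convergence.
\end{proof}

\section{Proof of Theorem \ref{tri}}\label{proof}

\subsection{Reduction to operators of finite rank}
Theorem \ref{tri} follows from the next estimate.

\begin{proposition}\label{restricted}
Let $0<r_1\le r_2\le r_3$, and let $F,G,H$ be contractions with ranks at most $r_1,r_2,r_3$, respectively. For every $\varepsilon>0$,
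\[
|\Lambda(F,G,H)|\lesssim_\varepsilon(r_3/r_1)^\varepsilon\min\big\{(r_1r_2)^{1/2},\ r_1^{4/7}(r_2r_3)^{3/14}\big\}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tri}]
The form $\Lambda$ is invariant under cyclic permutations, and $\overline{\Lambda(F,G,H)}=\Lambda(F^*,H^*,G^*)$. So the proposition applies to ranks in any order. With $\rho=\max_ir_i/\min_ir_i$, it gives the bound $c_\varepsilon\rho^\varepsilon\prod_ir_i^{\theta_i}$ for every vertex $\theta$ of $\mathcal H$, and hence for every $\theta\in\mathcal H$.

Starting from the interior point $(1/p_i)$, move a small amount $2\delta$ from the exponent of the largest rank to that of the smallest, and take $\varepsilon=\delta$. We obtain
\[
|\Lambda(F,G,H)|\lesssim\rho^{-\delta}r_1^{1/p_1}r_2^{1/p_2}r_3^{1/p_3}.
\]
A general $F\in L_{p_1}$ is the sum over $i\in\Z$ of the operators $F\chi_{(\mu(2^{i+1},F),\,\mu(2^i,F)]}(|F|)$. These have rank at most $2^{i+1}$ and norm at most $\mu(2^i,F)$. The numbers $f_i=2^{i/p_1}\mu(2^i,F)$ satisfy $\|(f_i)\|_{\ell_{p_1}}\lesssim\|F\|_{p_1}$. Treating $G$ and $H$ in the same way, we get
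\[
|\Lambda(F,G,H)|\lesssim\sum_{j,k\in\Z}2^{-\delta\max(|j|,|k|)}\sum_if_i\,g_{i+j}\,h_{i+k}.
\]
H\"older's inequality completes the proof.
\end{proof}

\subsection{Families indexed by dyadic squares}
We use dyadic intervals of integers in $[0,2^N)$. For any set $I$ put $P_I=\sum_{j\in I\cap[0,2^N)}P_j$. The maps $\Ex_k(x)=\sum_{|A|=2^k}P_AxP_A$, $0\le k\le N$, are the conditional expectations onto an increasing sequence of subalgebras $\A_k$.

Let $\D$ be the set of dyadic squares $Q=A\times B$, and write $\ell(Q)=|A|=|B|$. The largest square is $Q_0$, and $\widehat Q$ is the parent of $Q\ne Q_0$. A \emph{family} is a collection $X=(X_Q)_{Q\in\D}$ in $L_1(\A)\cap\A$. Put
\[
X_Q^-=\sum_{\widehat{Q'}=Q}X_{Q'},\qquad dX_Q=X_Q-X_Q^-,
\]
so that $X_Q=\sum_{Q'\subset Q}dX_{Q'}$. We measure families by
\[
\|X\|_\D=\max_Q\|X_Q\|,\qquad V(X)=\sum_Q\|dX_Q\|_1,\qquad V_+(X)=\sum_{\ell(Q)>1}\|dX_Q\|_1 .
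\]
We write $yXz=(yX_Qz)_Q$ and $X^\dagger_{B\times A}=X_{A\times B}^*$. A family is \emph{local} if $X_{A\times B}=P_AX_{A\times B}P_B$ for all squares. An operator $F$ defines the local family $\bF_{A\times B}=P_AFP_B$, for which $V_+(\bF)=0$.

Let $\W$ be the set of maximal dyadic cubes contained in $\{a+b+c\ge2^N\}$. For $Q=A\times B$ put
\[
t(Q)=2^N-\min A-\min B,\qquad J(Q)=[t(Q),t(\widehat Q)),\qquad J(Q_0)=\emptyset .
\]
The number $t(Q)$ is a multiple of $\ell(Q)$. Hence a dyadic cube $Q\times C$ lies in the half-space if and only if $\min C\ge t(Q)$, and it belongs to $\W$ if and only if $C\subset J(Q)$. For local families define
\[
\Lambda(X,Y,Z)=\sum_{A\times B\times C\in\W}\tau(X_{A\times B}Y_{B\times C}Z_{C\times A}).
\]
This form is cyclically invariant, and $\Lambda(\bF,\bG,\bH)=\Lambda(F,G,H)$. The intervals $J(Q')$ with $Q'\supset Q$ partition $[t(Q),2^N)$. Therefore
\begin{equation}\label{onejump}
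\Lambda(X,\bG,\bH)=\sum_Q\tau\big(dX_Q\,G\,P_{[t(Q),2^N)}\,H\big).
\end{equation}

A \emph{weight} is a family $\beta$ of positive operators with $\beta_{A\times B}=P_B\beta_{A\times B}P_B$. It defines a seminorm on local families by
\[
[Y]_\beta=\Big(\sum_{A\times B\times C\in\W}\big\|\beta_{A\times B}^{1/2}Y_{B\times C}\big\|_2^2\Big)^{1/2}.
\]

Proposition \ref{restricted} rests on the following two propositions.

\begin{proposition}\label{remainder}
For $i=1,2,3$ let $F_i$ be a contraction with $\rk F_i\le r_i$, and put $s_i(\nu)=\min\{1,(r_i/\nu)^{1/2}\}$. Let $\nu>0$, and let $X_i$ be local families with
\begin{equation}\label{approx}
\|\bF_i-X_i\|_\D\le\kappa\,s_i(\nu),\qquad V(X_i)\le\kappa\,\nu s_i(\nu).
\end{equation}
Then
\[
|\Lambda(\bF_1-X_1,\bF_2-X_2,\bF_3-X_3)|\lesssim_\kappa\sum_{j\ge0}2^j\nu\prod_{i=1}^3s_i(2^j\nu).
\]
\end{proposition}

\begin{proposition}\label{structure}
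Let $G$ be a contraction with $\rk G\le r$. Let $0<\sigma\le1$ and $2<q<\infty$, and let $\mathcal P$ be a finite set of nonzero projections of finite trace. There is a local family $X$ with the following properties, where the constants depend only on $q$.
\begin{enumerate}[{\rm (i)}]
\item $\|\bG-X\|_\D\lesssim\sigma$ and $V(X)\lesssim r/\sigma$.
\item There are factorizations $dX_Q=u_Qv_Q$ such that
\[
\Big\|\sum_Qu_Qu_Q^*\Big\|_q+\Big\|\sum_Qv_Q^*v_Q\Big\|_q\lesssim\sigma^{-3}r^{1/q}.
\]
\item If $e\in\mathcal P$ and $\beta$ is a weight with $\beta=e\beta e$, then
\[
[\bG-X]_\beta^2\lesssim\sigma^2V(\beta)+|\mathcal P|\,\|\beta\|_\D\,\sigma^{-2}\tau(e)^{1/q'}r^{1/q}.
\]
\end{enumerate}
\end{proposition}

All the constructions below proceed by induction from small squares to large ones.

\subsection{Proof of Proposition \ref{remainder}}
We need three lemmas. The first produces families satisfying \eqref{approx}.

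\begin{lemma}\label{greedy}
Let $F\in L_1(\A)\cap\A$ and $s>0$. Let $(\pi_k)$ and $(\pi'_k)$ be increasing sequences of projections with $\pi_k,\pi_k'\in\A_k$. Put $T_Q=\pi_k\bF_Q\pi'_k$ when $\ell(Q)=2^k$. There is a local family $X$ with $X_Q=\pi_kX_Q\pi_k'$ such that
\[
\|T-X\|_\D\le s,\qquad V(X)\le\|F\|_2^2/s,\qquad\sum_Q\rk dX_Q\le\|F\|_2^2/s^2 .
\]
If $\|F\|\le s$, one can take $X=0$.
\end{lemma}

\begin{proof}
Put $R_Q^\circ=T_Q-X_Q^-$ and $dX_Q=R_Q^\circ\chi_{(s,\infty)}(|R^\circ_Q|)$. Then $X$ has the stated supports, and $R=T-X$ satisfies $\|R\|_\D\le s$.

The maps $\Pi_k(x)=\pi_kx\pi_k'$ are increasing orthogonal projections on $L_2$; put $\Pi_{-1}=0$. For $\ell(Q)=2^k$, the operator $dT_Q$ is the $Q$-block of $(\Pi_k-\Pi_{k-1})F$. Hence $\sum_Q\|dT_Q\|_2^2\le\|F\|_2^2$. The terms of the sum $R^\circ_Q=dT_Q+\sum_{\widehat{Q'}=Q}R_{Q'}$ are mutually orthogonal in $L_2$, so
\[
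\|R_Q\|_2^2+\|dX_Q\|_2^2=\|dT_Q\|_2^2+\sum_{\widehat{Q'}=Q}\|R_{Q'}\|_2^2 .
\]
Summing over $Q$ gives $\sum_Q\|dX_Q\|_2^2\le\|F\|_2^2$. It remains to note that $s^2\rk dX_Q\le s\|dX_Q\|_1\le\|dX_Q\|_2^2$.
\end{proof}

Summing the moduli of the jumps of a family gives positive majorants with the right variation, but with no control of the norm. The next lemma provides both.

\begin{lemma}\label{majorant}
For every local family $X$ there are families $\alpha,\beta$ of positive operators with $X_Q\prec(\alpha_Q,\beta_Q)$ and
\[
\max\{\|\alpha\|_\D,\|\beta\|_\D\}\le3\|X\|_\D,\qquad V(\alpha)+V(\beta)\le6V(X).
\]
The support of $\alpha_Q$ (respectively $\beta_Q$) lies under the supremum of the left (respectively right) supports of the $X_{Q'}$ with $Q'\subset Q$. In particular $\beta$ and $\alpha^\dagger$ are weights, and for all local $Y,Z$,
\begin{equation}\label{CS}
|\Lambda(X,Y,Z)|\le[Y]_\beta\,[Z^\dagger]_{\alpha^\dagger}.
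\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|X\|_\D=1$. Let $\phi(t)=(\frac12-\frac1t)_+$, so that $\phi\le\frac12$ and $\phi(t)\le\frac14(t-2)_+$. We claim that
\begin{equation}\label{cap}
x\prec(a,b)\quad\Longrightarrow\quad x\prec\big(\min(a,2),\ b+x^*\phi(a)x\big).
\end{equation}
Indeed, let $\theta=1-2\phi(a)$. Then $\theta x\prec(\theta^2a,b)$ and $(1-\theta)x\prec(4\phi(a),x^*\phi(a)x)$. Adding these relations gives \eqref{cap}, because $\theta^2a+4\phi(a)=\min(a,2)$.

Suppose that $\alpha$ and $\beta$ are defined on the children of $Q$. Put
\[
a=\alpha_Q^-+|dX_Q^*|,\qquad b=\beta_Q^-+|dX_Q|+X_Q^*\phi(a)X_Q,
\]
and define
\[
\alpha_Q=\min(a,2)+X_Q\phi(b)X_Q^*,\qquad\beta_Q=\min(b,2).
\]
By induction, $X_Q\prec(a,\beta_Q^-+|dX_Q|)$. Applying \eqref{cap} and then its adjoint version, we get $X_Q\prec(\alpha_Q,\beta_Q)$. The statements about norms and supports are clear.

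Let $\omega_Q=\tau((a-2)_+)+\tau((b-2)_+)$. Then
\[
\tau(d\alpha_Q+d\beta_Q)\le2\|dX_Q\|_1-\tfrac34\omega_Q,\qquad
\|d\alpha_Q\|_1+\|d\beta_Q\|_1\le2\|dX_Q\|_1+\tfrac54\omega_Q .
\]
The left side of the first inequality sums to $\tau(\alpha_{Q_0}+\beta_{Q_0})\ge0$. Thus $\sum_Q\omega_Q\le\frac83V(X)$, and the second inequality gives the bound on the variations. Finally, \eqref{CS} follows from $X_Q=\alpha_Q^{1/2}z_Q\beta_Q^{1/2}$ with $\|z_Q\|\le1$ and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{embed}
Let $Y$ be a local family, $e$ a projection, and $\beta$ a weight with $\beta=e\beta e$. Then
\[
[Y]_\beta^2\lesssim\|Y\|_\D^2\,V(\beta)+\|\beta\|_\D\,\|eY\|_\D\,V_+(eY).
\]
\end{lemma}

\begin{proof}
For $Q=A\times B$ let $K(Q)=[t(Q)-2\ell(Q),t(Q))$. With $C$ running over the dyadic intervals of length $\ell(Q)$, put
\[
\gamma_Q=\sum_{C\subset J(Q)}|Y_{B\times C}^*|^2,\qquad
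\zeta_Q=\sum_{C\subset K(Q)}|Y_{B\times C}^*|^2,\qquad
\zeta^\circ_Q=\sum_{C\subset K(Q)}|(Y^-_{B\times C})^*|^2 .
\]
Then $[Y]_\beta^2=\sum_Q\tau(\beta_Q\gamma_Q)$. The last two sums have at most two terms each, so their norms are $\lesssim\|Y\|_\D^2$.

Let $Q'=A'\times B'$ be a child of $Q$. Since $t(Q)-\ell(Q)\le t(Q')\le t(Q)$, the disjoint intervals $K(Q')$ and $J(Q')$ both lie in $K(Q)$. As $Y$ is local, it follows that $\zeta_{Q'}+\gamma_{Q'}\le P_{B'}\zeta_Q^\circ P_{B'}$. Therefore
\begin{align*}
\sum_{\widehat{Q'}=Q}\tau\big(\beta_{Q'}(\zeta_{Q'}+\gamma_{Q'})\big)&\le\tau(\beta_Q^-\zeta_Q^\circ)\\
&=\tau(\beta_Q\zeta_Q)-\tau(d\beta_Q\,\zeta_Q^\circ)+\tau\big(\beta_Q(\zeta^\circ_Q-\zeta_Q)\big).
\end{align*}
Sum this over all $Q$ with $\ell(Q)>1$. The terms $\tau(\beta_Q\zeta_Q)$ telescope, and $\tau(\beta_{Q_0})\le V(\beta)$. We obtain
\[
[Y]_\beta^2\lesssim\|Y\|_\D^2V(\beta)+\|\beta\|_\D\sum_{\ell(Q)>1}\|e(\zeta_Q^\circ-\zeta_Q)e\|_1 .
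\]
Finally,
\[
\|e(\zeta_Q^\circ-\zeta_Q)e\|_1\le5\|eY\|_\D\sum_{C\subset K(Q)}\|e\,dY_{B\times C}\|_1,
\]
and for a given square $B\times C$ there are at most two intervals $A$ with $C\subset K(A\times B)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{remainder}]
Suppose that local families $Y_1,Y_2,Y_3$ satisfy $\|Y_i\|_\D\le1$ and $V_+(Y_i)\le\lambda$ for every $i$, and $V(Y_i)\le\lambda$ for at least one $i$. Cyclic invariance, Lemma \ref{majorant} and Lemma \ref{embed} with $e=1$ give
\begin{equation}\label{normalized}
|\Lambda(Y_1,Y_2,Y_3)|\lesssim\lambda .
\end{equation}

Put $X_i^0=X_i$. For $j\ge1$, Lemma \ref{greedy} with $\pi_k=\pi'_k=1$ provides families $X_i^j$ which satisfy \eqref{approx} with $2^j\nu$ in place of $\nu$ and with constant $1$. Let
\[
\Lambda_j=\Lambda(\bF_1-X_1^j,\bF_2-X_2^j,\bF_3-X_3^j).
\]
The difference $\Lambda_j-\Lambda_{j+1}$ is a sum of three terms. In each of them one entry is $X_i^{j+1}-X_i^j$, and the other two have the form $\bF_l-X_l^j$ or $\bF_l-X_l^{j+1}$. Recall that $V_+(\bF_l)=0$. After normalizing the entries, \eqref{normalized} gives
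\[
|\Lambda_j-\Lambda_{j+1}|\lesssim_\kappa2^j\nu\prod_is_i(2^j\nu).
\]
For $j\ge1$, each of the finitely many terms of $\Lambda_j$ is bounded by
\[
\big(\|F_1\|_1+V(X_1^j)\big)\,s_2(2^j\nu)\,s_3(2^j\nu),
\]
which tends to $0$. So $\Lambda_j\to0$, and summation over $j$ finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{structure}}
The family given by Lemma \ref{greedy} may be large in directions in which all blocks of the original operator are small. The following lemma corrects this without increasing the order of the variation.

\begin{lemma}\label{reset}
Let $T,Z$ be families and let $z$ be a measurable operator. Suppose that $\|T-Z\|_\D\le s$ and $\|zT\|_\D\le s$. Then there is a family $X$ with
\[
\|T-X\|_\D+\|zX\|_\D\lesssim s,\qquad V(X)+V(zX)\lesssim V(Z).
\]
The left (respectively right) support of $X_Q$ lies under the supremum of the left (respectively right) supports of the $T_{Q'}$ and $Z_{Q'}$ with $Q'\subset Q$.
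\end{lemma}

\begin{proof}
Define
\[
U^\circ_Q=\begin{pmatrix}Z_Q-X_Q^-\\ zX_Q^-\end{pmatrix},\qquad
e_Q=\chi_{(4s,\infty)}(|U_Q^\circ|),\qquad X_Q=X_Q^-e_Q^\perp+T_Qe_Q .
\]
The statement about supports follows by induction. We have
\[
U_Q:=\begin{pmatrix}Z_Q-X_Q\\ zX_Q\end{pmatrix}
=U_Q^\circ e_Q^\perp+\begin{pmatrix}Z_Q-T_Q\\ zT_Q\end{pmatrix}e_Q .
\]
Hence $\|U_Q\|\le6s$, which gives the norm estimates.

Let $\omega_Q=\|U^\circ_Qe_Q\|_1$, so that $\omega_Q\ge4s\,\tau(e_Q)$. The last term in the formula for $U_Q$ has $L_1$-norm at most $2s\,\tau(e_Q)\le\omega_Q/2$. Therefore
\[
\|U_Q\|_1+\tfrac12\omega_Q\le\|U_Q^\circ\|_1\le\|dZ_Q\|_1+\sum_{\widehat{Q'}=Q}\|U_{Q'}\|_1 ,
\]
and summation gives $\sum_Q\omega_Q\le2V(Z)$. The column $U_Q-U_Q^\circ$ has entries $-dX_Q$ and $z\,dX_Q$, and its $L_1$-norm is at most $\frac32\omega_Q$. This bounds both variations.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
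\emph{Step 1: reduction to a fixed pair of test operators.} We prove the following claim. Given $w,w'\ge0$ with $\|w\|_{q'},\|w'\|_{q'}\le r^{1/q'}$, there are a local family $X$ satisfying (i) and (iii), and positive families $a,b$ with $dX_Q\prec(a_Q,b_Q)$, such that
\begin{equation}\label{claim}
\sum_Q\tau(wa_Q+w'b_Q)\lesssim\sigma^{-3}r .
\end{equation}
All constants depend only on $q$.

The claim implies the proposition. Indeed, fix the constants in (i) and (iii) to be those of the claim. The triples $(X,a,b)$ satisfying (i), (iii) and $dX_Q\prec(a_Q,b_Q)$ form a convex set. Hence the corresponding pairs $(\sum_Qa_Q,\sum_Qb_Q)$ form a convex set of positive elements of $L_q\oplus L_q$. By \eqref{claim} and the Hahn--Banach theorem, its distance from $0$ is $\lesssim\sigma^{-3}r^{1/q}$. Choose a triple that nearly attains this distance, and write $dX_Q=a_Q^{1/2}z_Qb_Q^{1/2}$ with $\|z_Q\|\le1$. Then (ii) holds with $u_Q=a_Q^{1/2}z_Q$ and $v_Q=b_Q^{1/2}$.

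\smallskip
\emph{Step 2: splitting $G$.} Add $|\mathcal P|^{-1}\sum_{e\in\mathcal P}(r/\tau(e))^{1/q'}e$ to $w$. Then $\|w\|_{q'}\le2r^{1/q'}$ and
\begin{equation}\label{eta}
e\le\eta_ew,\qquad\text{where }\eta_e=|\mathcal P|\,(\tau(e)/r)^{1/q'},\quad e\in\mathcal P .
\end{equation}
Let $\widetilde w$ be given by Lemma \ref{doob}(ii). Put $p_0=\chi_{[0,1]}(\widetilde w)$ and $p_i=\chi_{(2^{i-1},2^i]}(\widetilde w)$ for $i\ge1$. Define $p'_j$ from $w'$ in the same way. Since $P_BwP_B\le\widetilde w$ for every dyadic interval $B$, and likewise for $w'$, we have
\begin{equation}\label{far}
\|w^{1/2}P_Bp_i\|\le2^{i/2},\qquad\|p'_jP_B(w')^{1/2}\|\le2^{j/2}.
\end{equation}
Put $G^{ij}=p_iGp_j'$ and $s_{ij}=\sigma(1+i+j)^{-3}$. By Chebyshev's inequality,
\begin{equation}\label{energy}
E_{ij}:=\|G^{ij}\|_2^2\le\min\{r,\tau(p_i),\tau(p_j')\}\lesssim2^{-q'\max(i,j)}\,r .
\end{equation}

\smallskip
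\emph{Step 3: approximating one piece.} Fix $i,j$, and write $T=\bG^{ij}$, $s=s_{ij}$ and $E=E_{ij}$. Put
\[
z=s2^{-i/2}w^{1/2},\quad z'=s2^{-j/2}(w')^{1/2},\quad y=(1+z^2)^{1/2},\quad y'=(1+z'^2)^{1/2}.
\]
Note that $|yx|^2=|x|^2+|zx|^2$ for every $x$. By \eqref{far},
\[
\|zT\|_\D\le s,\qquad\|yTz'\|_\D\le2s .
\]
Apply Lemma \ref{greedy} to $G^{ij}$ with $\pi_k=\pi_k'=1$, and then Lemma \ref{reset}. We get a local family $X'$ with
\[
\|y(T-X')\|_\D\lesssim s,\qquad V(yX')\lesssim E/s .
\]
Next apply the adjoint version of Lemma \ref{reset} to the families $yT$ and $yX'$, with $z'$ acting on the right and with a constant multiple of $s$. Write the resulting family as $yX^{ij}$. Then
\begin{equation}\label{piece}
\|y(T-X^{ij})\|_\D\lesssim s,\qquad V(yX^{ij}y')\lesssim E/s .
\end{equation}
The family $X^{ij}$ is local. For right supports this is immediate. For left supports, let $Q=B\times C$. The bounded operator $P_B^\perp y^{-1}$ annihilates $yT_{Q'}$ and $yX'_{Q'}$ for all $Q'\subset Q$, so it annihilates $yX^{ij}_Q$.

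Let $\xi_Q=y\,dX_Q^{ij}\,y'$, which belongs to $L_1(\A)\cap\A$. Then $dX^{ij}_Q\prec(a^{ij}_Q,b^{ij}_Q)$, where
\[
a_Q^{ij}=2^{(j-i)/2}\,y^{-1}|\xi_Q^*|\,y^{-1},\qquad b^{ij}_Q=2^{(i-j)/2}\,y'^{-1}|\xi_Q|\,y'^{-1}.
\]
Since $w\le2^is^{-2}y^2$ and $w'\le2^js^{-2}y'^2$, \eqref{piece} gives
\begin{equation}\label{piece2}
\sum_Q\tau(wa_Q^{ij}+w'b_Q^{ij})\lesssim2^{(i+j)/2}s^{-3}E .
\end{equation}
For $e\in\mathcal P$, \eqref{eta} gives $e\le\eta_e2^is^{-2}y^2$. So if $\beta=e\beta e$ is a weight, then Lemma \ref{embed} and \eqref{piece} give
\begin{equation}\label{piece3}
[T-X^{ij}]_\beta\lesssim s\,V(\beta)^{1/2}+\big(\|\beta\|_\D\,\eta_e\,2^is^{-2}E\big)^{1/2}.
\end{equation}

\smallskip
\emph{Step 4: summation.} For a large integer $I$ let
\[
G^{\rm tail}=G-\sum_{i,j\le I}G^{ij},\qquad X=\bG^{\rm tail}+\sum_{i,j\le I}X^{ij}.
\]
Then $\bG-X=\sum_{i,j\le I}(\bG^{ij}-X^{ij})$. As $I\to\infty$, the operator $G^{\rm tail}$ tends to $0$ in $L_1$ and in $L_q$. Majorize each jump $x$ of $\bG^{\rm tail}$ by $(|x^*|,|x|)$. Since $\D$ is finite, the contributions of the tail to $V(X)$ and to \eqref{claim} are at most $r$ when $I$ is large.

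Because $q'>1$, \eqref{energy} shows that the bounds \eqref{piece}, \eqref{piece3} and \eqref{piece2} are summable over $i,j$. Their sums give (i), (iii) and \eqref{claim}, respectively.
\end{proof}

\subsection{Proof of Proposition \ref{restricted}}
After multiplying the trace by a constant, we may assume that $r_1=1$. We use the notation of Proposition \ref{remainder} with $(F_1,F_2,F_3)=(F,G,H)$.

For the first bound take $\nu=r_2$ and $X_2=X_3=0$. Let $X_1$ be given by Lemma \ref{greedy} with $\pi_k=\pi_k'=1$ and $s=r_2^{-1/2}$. By \eqref{onejump}, $|\Lambda(X_1,\bG,\bH)|\le V(X_1)\le r_2^{1/2}$. By Proposition \ref{remainder},
\[
|\Lambda(\bF-X_1,\bG,\bH)|\lesssim r_2^{1/2}\sum_{j\ge0}s_3(2^jr_2)\lesssim r_2^{1/2}(1+\log r_3).
\]
This proves the first bound.

For the second bound put $R=(r_2r_3)^{3/14}$. In view of the first bound we may assume that $R^2\le r_2$. Then $\nu:=(r_2r_3)^{4/7}=r_2r_3/R^2$ is at least $r_3$. The numbers $s_i=s_i(\nu)=(r_i/\nu)^{1/2}\le1$ satisfy
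\begin{equation}\label{numbers}
\nu s_1s_2s_3=(s_2s_3)^{-3}=R,\qquad s_2^2r_3=s_3^2r_2=s_1^{-1}(s_2s_3)^{-2}=R^2 .
\end{equation}
Fix a large $q$. We write $\lessapprox$ for inequalities that hold up to a factor $c_q\,r_3^{c/q}$, where $c$ is an absolute constant. It suffices to show that $|\Lambda(F,G,H)|\lessapprox R$.

\smallskip
\emph{Step 1: decomposition of $F$.} Apply Lemma \ref{doob}(i) to $|F|+|F^*|$ at level $s_1$. We get increasing projections $\pi_k\in\A_k$ with $\tau(\pi_N)\le2/s_1$. For $Q=A\times B$ of side $2^k$,
\[
\|\pi_k^\perp\bF_Q\pi_k^\perp\|\le\big\|\pi_k^\perp P_A|F^*|^{1/2}\big\|\,\big\||F|^{1/2}P_B\pi_k^\perp\big\|\le s_1,
\]
and
\[
\bF_Q-\pi_k^\perp\bF_Q\pi_k^\perp=\pi_k\bF_Q+\bF_Q\pi_k-\pi_k\bF_Q\pi_k .
\]
Apply Lemma \ref{greedy} at level $s_1$ to each of the three families on the right. Let $X_1$ be the corresponding signed sum of the results. Then $X_1$ satisfies \eqref{approx} with an absolute constant.

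Now apply Lemma \ref{greedy} to the same three families at the levels $2s_1,4s_1,\dots$. At the first level that is at least $1$, take the zero family. Taking consecutive differences, we write $X_1$ as a sum of $\lesssim1+\log r_3$ local families $Z$. For each $Z$ there are a number $s\in[s_1,1]$ and a projection $e_Z$ such that
\begin{equation}\label{atom}
\|Z\|_\D\lesssim s,\qquad V(Z)\lesssim1/s,\qquad Z=e_ZZe_Z,\qquad\tau(e_Z)\lesssim s^{-2}.
\end{equation}
Here $e_Z$ is the supremum of the left and right supports of the jumps of $Z$. Moreover, $Z=Z\pi_N$ or $Z=\pi_NZ$. Let $\mathcal P$ consist of the nonzero projections among $\pi_N$ and the $e_Z$. Then $|\mathcal P|\lessapprox1$.

\smallskip
\emph{Step 2: decomposition of $G$ and $H$.} Apply Proposition \ref{structure} with this set $\mathcal P$ to $(G,r_2,s_2)$ and to $(H^*,r_3,s_3)$. Call the resulting families $X_2$ and $X_3^\dagger$. Then $X_2$ and $X_3$ satisfy \eqref{approx} with a constant depending on $q$. Put $Y_i=\bF_i-X_i$. By trilinearity,
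\begin{equation}\label{five}
\begin{split}
\Lambda(F,G,H)={}&\Lambda(\bF,X_2,\bH)+\Lambda(\bF,\bG,X_3)-\Lambda(\bF,X_2,X_3)\\
&+\Lambda(X_1,Y_2,Y_3)+\Lambda(Y_1,Y_2,Y_3).
\end{split}
\end{equation}
By Proposition \ref{remainder}, the last term is $\lesssim\nu s_1s_2s_3=R$.

\smallskip
\emph{Step 3: the first three terms.} By Proposition \ref{structure}(ii) we can write $(dX_2)_Q=u_Qv_Q$ and $(dX_3)_Q=u'_Qv'_Q$. The rows $u=(u_Q)$, $u'=(u'_Q)$ and the columns $v=(v_Q)$, $v'=(v'_Q)$ satisfy
\[
\|u\|_{2q},\ \|v\|_{2q}\lessapprox s_2^{-3/2},\qquad\|u'\|_{2q},\ \|v'\|_{2q}\lessapprox s_3^{-3/2}.
\]
Also $\|F\|_p\le1$ for all $p\ge1$, since $r_1=1$.

By \eqref{onejump}, $\Lambda(\bF,X_2,\bH)=\tau(Fu\widetilde v)$, where $\widetilde v$ is the column with entries $v_QHP_{[t(Q),2^N)}$. This column is a triangular truncation of $vH$. Lemma \ref{trunc} and H\"older's inequality give
\[
|\Lambda(\bF,X_2,\bH)|\lesssim\|F\|_{q'}\|u\|_{2q}\|v\|_{2q}\lessapprox s_2^{-3}\le R .
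\]
In the same way, truncating the row $Gu'$ gives $|\Lambda(\bF,\bG,X_3)|\lessapprox s_3^{-3}\le R$.

For the third term, expand $X_2$ and $X_3$ into their jumps. Let $Q=B\times C$ and $Q'=C'\times A'$. The product $(dX_2)_Q(dX_3)_{Q'}$ vanishes unless $C\cap C'\ne\emptyset$. In that case the dyadic cubes $A_0\times B_0\times C_0$ with $Q\subset B_0\times C_0$ and $Q'\subset C_0\times A_0$ form a chain. This chain contains exactly one cube of $\W$ if its smallest member lies in the half-space, and none otherwise. So the number of such cubes in $\W$ is
\[
\delta_{Q,Q'}=\mathbf 1_{\ell(Q)\ge\ell(Q')}\,\mathbf 1_{t(Q)\le\min A'}+\mathbf 1_{\ell(Q)<\ell(Q')}\,\mathbf 1_{\min B\ge t(Q')} .
\]
Consequently
\[
\Lambda(\bF,X_2,X_3)=\tau(Fu\Gamma v'),\qquad\Gamma=\big[\delta_{Q,Q'}\,v_Qu'_{Q'}\big]_{Q,Q'}.
\]
Each of the four indicator functions defines a triangular truncation. Lemma \ref{trunc} therefore gives $\|\Gamma\|_q\lesssim\|vu'\|_q$, and
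\[
|\Lambda(\bF,X_2,X_3)|\lesssim\|F\|_{(q/2)'}\|u\|_{2q}\|v\|_{2q}\|u'\|_{2q}\|v'\|_{2q}\lessapprox(s_2s_3)^{-3}=R .
\]

\smallskip
\emph{Step 4: the fourth term.} It suffices to estimate $\Lambda(Z,Y_2,Y_3)$ for each nonzero $Z$ from Step 1. Suppose that $Z=Z\pi_N$. In the other case the roles of the indices $2$ and $3$ are exchanged, and \eqref{numbers} is symmetric in them.

Let $\alpha,\beta$ be given by Lemma \ref{majorant} for $Z$. Then $\beta=\pi_N\beta\pi_N$ and $\alpha=e_Z\alpha e_Z$. By \eqref{atom} and Proposition \ref{structure}(iii),
\[
[Y_2]_\beta^2\lessapprox\frac{s_2^2}{s}+\frac{s}{s_1s_2^2},\qquad
[Y_3^\dagger]_{\alpha^\dagger}^2\lessapprox\frac{s_3^2}s+\frac1{ss_3^2}\le\frac2{ss_3^2}.
\]
Lemma \ref{embed} with $e=1$ gives a second bound,
\[
[Y_3^\dagger]^2_{\alpha^\dagger}\lesssim\frac{s_3^2}s+sr_3\le2sr_3,
\]
because $s_3^2=s_1^2r_3\le s^2r_3$. Combining these estimates with \eqref{CS} and \eqref{numbers}, we obtain
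\[
|\Lambda(Z,Y_2,Y_3)|^2\lessapprox\frac{s_2^2}s\cdot sr_3+\frac s{s_1s_2^2}\cdot\frac1{ss_3^2}=2R^2 .
\]
All five terms of \eqref{five} are thus $\lessapprox R$. This proves Proposition \ref{restricted}, and with it Theorem \ref{tri}.\qed

\section{Proof of Theorem \ref{div}}\label{counter}

We treat the two settings together. In the first, let $\mathcal B=\Ra$, $\rho_k=A_k$ and $N_k=M_k^2$. In the second, let $\mathcal B=L_\infty(G_m)\bar\otimes\Ra$, $\rho_k=r_k$ and $N_k=M_k$. In both cases $\mathcal B$ is an infinite tensor product over $k$ with normalized trace $\varphi$. The $k$-th factor contains $\mathbb M_{m_k}$ and the unitary $\rho_k$, which has order $m_k$. The maps $S_{N_k}$ are conditional expectations onto increasing subalgebras.

For $n=\sum_kn_kN_k$ with $0\le n_k<m_k$, write $\rho^n=\prod_k\rho_k^{n_k}$. The following fact is immediate from the definitions. If $n_k=0$ for $k<k_0$ and $y\in\bigotimes_{k<k_0}\mathbb M_{m_k}$, then
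\begin{equation}\label{spectrum}
\text{the Fourier spectrum of $y\rho^n$ lies in $[n,n+N_{k_0})$.}
\end{equation}

\subsection{The building blocks}
Let $\ell\ge1$ and $d=2^\ell$. The $\ell$-th block uses a finite set of indices $k$, all larger than those used by the earlier blocks.

First take $\ell$ indices. The tensor product of the corresponding algebras $\mathbb M_{m_k}$ is a matrix algebra of size at least $d$. It therefore contains matrix units $(\epsilon_{ij})_{1\le i,j\le d}$ such that $\epsilon=\sum_j\epsilon_{jj}$ has trace at least $1/2$. Then take larger indices
\[
a_1<\dots<a_d<b_1<\dots<b_d,\qquad b_{j+1}\ge b_j+2 .
\]
Let $(h_{ij})$ be a Hadamard matrix of order $d$ with entries $\pm1$. Put
\begin{gather*}
n(j)=N_{b_j}+\sum_{i:\,h_{ij}=1}N_{a_i},\\
x_\ell=d^{-1/2}\sum_{i,j}\epsilon_{ij}\,\rho_{a_i}^*\rho^{n(j)},\qquad
w_j=d^{-1/2}\sum_ih_{ij}\,\epsilon_{ij}\,\rho_{a_i}^*\rho^{n(j)} .
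\end{gather*}
Up to diagonal unitaries on the left and right, $d^{1/2}x_\ell$ is the matrix with all entries equal to $1$. Hence $\|x_\ell\|_p\le d^{1/2-1/p}$, and
\[
x=\sum_{\ell\ge1}\ell\,x_\ell\in\bigcap_{1\le p<2}L_p(\mathcal B).
\]
The $w_j$ are the columns of a unitary matrix, so
\begin{equation}\label{columns}
\sum_jw_j^*w_j=\sum_jw_jw_j^*=\epsilon,\qquad\sum_j\|w_j\|_1\le1 .
\end{equation}

We have $\rho_{a_i}^*\rho^{n(j)}=\rho^n$, where
\[
n=n(j)-N_{a_i}\ \text{ if }h_{ij}=1,\qquad n=n(j)+(m_{a_i}-1)N_{a_i}\ \text{ if }h_{ij}=-1 .
\]
By \eqref{spectrum}, the $(i,j)$ term of $x_\ell$ has its spectrum in $[N_{b_j},n(j))$ in the first case, and in $[n(j),N_{b_j+1})$ in the second. The intervals $[N_{b_j},N_{b_j+1})$ are disjoint for all $j$ and $\ell$. Therefore
\begin{equation}\label{isolate}
2S_{n(j)}(x)-S_{N_{b_j}}(x)-S_{N_{b_j+1}}(x)=\ell\,w_j .
\end{equation}

\subsection{Divergence}

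\begin{proof}[Proof of Theorem \ref{div}]
(i) For the $\ell$-th block consider the bilinear form
\[
\Phi_\ell(y,z)=\sum_j\varphi(w_j^*yw_jz).
\]
By \eqref{columns} and the Cauchy--Schwarz inequality, $|\Phi_\ell(y,z)|\le\|y\|_2\|z\|_2$.

Let $e\ne0$ be a projection, and let $e_\ell$ be its conditional expectation onto the tensor factors that precede the $\ell$-th block. Then $e_\ell\to e$ in $L_2$. Since $e_\ell$ and the $w_j$ lie in different tensor factors,
\[
\Phi_\ell(e_\ell,e_\ell)=\varphi(\epsilon)\|e_\ell\|_2^2\ge\tfrac12\|e_\ell\|_2^2 .
\]
It follows that $\liminf_\ell|\Phi_\ell(e,e)|\ge\varphi(e)/2$. On the other hand, \eqref{columns} and \eqref{isolate} give
\[
|\Phi_\ell(e,e)|\le\max_j\|ew_je\|\le\frac4\ell\,\sup_n\|eS_n(x)e\| .
\]
So the supremum is infinite.

(ii) Arrange the numbers $n(j)$ of all blocks in an increasing sequence $(n_k)$. We have $N_{b_j}\le n(j)<2N_{b_j}$, and successive indices $b_j$ differ by at least $2$. Hence $n_{k+1}/n_k>2$.

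Apply Lemma \ref{doob}(i) to the positive and negative parts of the real and imaginary parts of $x$. This gives a projection $e'$ with $\varphi(e')>1/2$ and $\sup_k\|e'S_{N_k}(x)e'\|<\infty$. Suppose that $(S_{n_k}(x))$ converged b.a.u. Each $S_n(x)$ is a bounded operator, so there would be a projection $e''$ with $\varphi(e'')>1/2$ and $\sup_k\|e''S_{n_k}(x)e''\|<\infty$. Then $e=e'\wedge e''$ is nonzero, and \eqref{isolate} gives $\max_j\|ew_je\|\to0$ as $\ell\to\infty$. This contradicts the lower bound for $|\Phi_\ell(e,e)|$ obtained in (i).
\end{proof}

We end with the question left open by our two theorems.

\begin{question}
Does Theorem \ref{main} hold for $1<p\le7/4$? One source of the restriction is the factor $\sigma^{-3}$ in Proposition \ref{structure}(ii). The corresponding estimate in $L_1$ holds with $\sigma^{-1}$.
\end{question}

\appendix
\section{Almost uniform convergence}\label{app}

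A sequence $(x_n)$ of measurable operators converges to $x$ \emph{bilaterally almost uniformly} if for every $\varepsilon>0$ there is a projection $e$ such that $\tau(e^\perp)<\varepsilon$ and $\|e(x_n-x)e\|\to0$.

We recall the standard way of deducing this from a maximal inequality; compare \cite{JX,CXY}. Choose polynomials $f_j$ with $\|f-f_j\|_p\le4^{-j}$. The maximal inequality gives factorizations
\[
(S_n-\mathrm{id})(f-f_j)=a_jy_{j,n}b_j,\qquad\|y_{j,n}\|\le1,\qquad\|a_ja_j^*+b_j^*b_j\|_p\lesssim4^{-j}.
\]
The projections $e_j=\chi_{[0,2^{-j}]}(a_ja_j^*+b_j^*b_j)$ satisfy $\tau(e_j^\perp)\lesssim2^{-jp}$. Hence $e=\bigwedge_{j\ge j_0}e_j$ satisfies $\tau(e^\perp)<\varepsilon$ when $j_0$ is large. For $j\ge j_0$ and $n$ larger than the degree of $f_j$, we have $\|e(S_n(f)-f)e\|\le2^{-j}$. Thus $S_n(f)\to f$ b.a.u.

\begin{thebibliography}{99}

\bibitem{AU} A. Amenta and G. Uraltsev, \emph{The bilinear Hilbert transform in UMD spaces}, arXiv:1909.06416.

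\bibitem{Bi} P. Billard, \emph{Sur la convergence presque partout des s\'eries de Fourier--Walsh des fonctions de l'espace $L^2(0,1)$}, Studia Math. \textbf{28} (1967), 363--388.

\bibitem{Ca} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. \textbf{116} (1966), 135--157.

\bibitem{CKV} M. Caspers, A. Krishnaswamy-Usha and G. Vos, \emph{Multilinear transference of Fourier and Schur multipliers acting on non-commutative $L_p$-spaces}, arXiv:2206.00549.

\bibitem{CH} D. Chen and G. Hong, \emph{Vector-valued partial sums on unbounded Vilenkin systems}, arXiv:2609.22714.

\bibitem{CXY} Z. Chen, Q. Xu and Z. Yin, \emph{Harmonic analysis on quantum tori}, Comm. Math. Phys. \textbf{322} (2013), 755--805.

\bibitem{Cu} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. \textbf{1} (1971), 17--27.

\bibitem{DDPS} P. G. Dodds, T. K. Dodds, B. de Pagter and F. A. Sukochev, \emph{Lipschitz continuity of the absolute value and Riesz projections in symmetric operator spaces}, J. Funct. Anal. \textbf{148} (1997), 28--69.

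\bibitem{DFPS} P. G. Dodds, S. V. Ferleger, B. de Pagter and F. A. Sukochev, \emph{Vilenkin systems and generalized triangular truncation operator}, Integral Equations Operator Theory \textbf{40} (2001), 403--435.

\bibitem{FK} A. Frieze and R. Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica \textbf{19} (1999), 175--220.

\bibitem{Go} J. Gosselin, \emph{Almost everywhere convergence of Vilenkin--Fourier series}, Trans. Amer. Math. Soc. \textbf{185} (1973), 345--370.

\bibitem{HR} G. Hong and \'E. Ricard, \emph{Failure of almost uniform convergence for noncommutative martingales}, arXiv:2402.08560.

\bibitem{HWW} G. Hong, S. Wang and X. Wang, \emph{Pointwise convergence of noncommutative Fourier series}, Mem. Amer. Math. Soc. (2024); arXiv:1908.00240.

\bibitem{HZ} G. Hong and T. Zhao, \emph{The weak type $(1,1)$ estimate of Dirichlet means for unbounded noncommutative Vilenkin systems}, arXiv:2609.30779.

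\bibitem{Hu} R. A. Hunt, \emph{On the convergence of Fourier series}, in Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{HL1} T. Hyt\"onen and M. Lacey, \emph{Pointwise convergence of vector-valued Fourier series}, Math. Ann. \textbf{357} (2013), 1329--1361.

\bibitem{HL2} T. Hyt\"onen and M. Lacey, \emph{Pointwise convergence of Walsh--Fourier series of vector-valued functions}, Math. Res. Lett. \textbf{25} (2018), 561--580.

\bibitem{JLZZ} Y. Jiao, S. Luo, T. Zhao and D. Zhou, \emph{Almost uniform convergence for noncommutative Vilenkin--Fourier series}, arXiv:2506.14431.

\bibitem{Ju} M. Junge, \emph{Doob's inequality for non-commutative martingales}, J. Reine Angew. Math. \textbf{549} (2002), 149--190.

\bibitem{JX} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. \textbf{20} (2007), 385--439.

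\bibitem{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. \textbf{7} (2000), 361--370.

\bibitem{NR} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier multipliers into Schur multipliers and sumsets in a discrete group}, Canad. J. Math. \textbf{63} (2011), 1161--1187.

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1459--1517.

\bibitem{Sj} P. Sj\"olin, \emph{An inequality of Paley and convergence a.e.\ of Walsh--Fourier series}, Ark. Mat. \textbf{7} (1969), 551--570.

\end{thebibliography}

\end{document}
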